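\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\PlH}{\textnormal{\textsc{Pl-Holant}}}
\newcommand{\numP}{\textnormal{\#\textbf{P}}}
\newcommand{\FP}{\textnormal{\textbf{FP}}}
\newcommand{\One}{\mathrm{One}}
\newcommand{\A}{\mathtt{A}}
\newcommand{\B}{\mathtt{B}}
\newcommand{\Cc}{\mathtt{C}}

\title{Planar Holant Problems:\\ FKT is Optimal, but Tractability is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The FKT algorithm counts perfect matchings in planar graphs in polynomial time. Curticapean and Wang (2026) showed that the exponent $\omega/2$ of its fastest implementation is optimal, where $\omega$ is the matrix multiplication exponent. The Holant programme seeks such answers for all planar counting problems defined by local constraints on Boolean edge variables.

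We prove that no effective classification of these problems exists: unless $\FP=\numP$, it is undecidable whether a planar Boolean Holant problem can be solved in polynomial time. This holds already for a single $0/1$-valued signature.

When edges carry indeterminate weights and may be pinned, we nevertheless determine all possible complexities. Every finite set of complex-valued Boolean signatures needs $O(n)$ arithmetic operations, or needs $n^{\omega/2+o(1)}$ operations, or is as hard as the permanent. Only matchgates occur in the middle case. In this setting, FKT is thus optimal for every tractable problem of superlinear complexity. The boundary between the first and the last case remains undecidable.
\end{abstract}

\section{Introduction}

Some counting problems that are \numP-hard in general become easy in the plane. The classical example is counting perfect matchings, which the algorithm of Fisher, Kasteleyn and Temperley (FKT) reduces to a Pfaffian~\cite{Kas63,TF61}. Valiant's holographic algorithms~\cite{Val08} carry this method over to many other problems.

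\emph{Holant problems} provide a common language for these examples. A \emph{signature} is a function $f\colon\{0,1\}^d\to\mathbb{C}$. For a set $\F$ of signatures, an instance of $\PlH(\F)$ is a plane graph with a signature $f_v\in\F$ at each vertex $v$. The task is to compute
\[
\sum_{\sigma\colon E\to\{0,1\}}\ \prod_{v} f_v(\sigma|_{E(v)}),
\]
where, as usual~\cite{CF22}, $f_v$ reads the edges at $v$ counterclockwise from a marked one.

Large parts of this landscape have been mapped. Cai and Fu~\cite{CF22} classified planar Boolean \#CSP, and found that holographic reductions to FKT explain every case in which planarity helps. Cai, Fu, Guo and Williams~\cite{CFGW22} classified $\PlH(\F)$ for symmetric signatures, and found an additional planar algorithm. Yet another appeared in the classification of six-vertex models~\cite{CFS21}. Each of these theorems gives an explicit list of the tractable cases.

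Curticapean and Wang~\cite{CW26} recently examined the tractable side more closely. They embedded the $m\times m$ determinant into the perfect matchings of a weighted grid with $O(m^2)$ vertices. Hence the exponent $\omega/2$ achieved by nested dissection~\cite{LRT79,Yus08} cannot be improved for perfect matchings.

\subsection*{Where does planar tractability end?}

Two questions remain for arbitrary signatures. Can the list of planar algorithms be completed? And which running times occur among the tractable problems? We answer the first question negatively. We answer the second one completely for problems with edge weights and pins.

\subsection*{Our results}

Our main theorem concerns the standard problem, with no weights and no auxiliary signatures. Let $W$ be the word problem of the group in Theorem~\ref{thm:BG} below. It is a recursively enumerable, undecidable set of words.

\begin{theorem}\label{thm:main}
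Given a word $w$, one can compute a signature $f_w\colon\{0,1\}^d\to\{0,1\}$ such that
\begin{itemize}
\item if $w\in W$, then $\PlH(\{f_w\})$ is \numP-hard;
\item if $w\notin W$, then $\PlH(\{f_w\})$ is solvable in polynomial time.
\end{itemize}
On general graphs, the Holant problem of $f_w$ is \numP-hard for every $w$.
\end{theorem}

Unless $\FP=\numP$, planar tractability is therefore undecidable, and the tractable signatures are not even recursively enumerable. Every effective list of tractable cases, finite or infinite, misses a problem that is hard in general and easy in the plane.

The proof uses the fact that a signature may be rotated but not reflected. With negative values, the phenomenon survives when reflections are allowed.

\begin{theorem}\label{thm:mirror}
Given a word $w$, one can compute a finite set $\F_w$ of $\{0,\pm1\}$-valued signatures, closed under reversing the order of the arguments, such that $\PlH(\F_w)$ is \numP-hard if $w\in W$ and solvable in polynomial time otherwise.
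\end{theorem}

For the second question, we give every edge $e$ an indeterminate weight $x_e$. An instance $\Omega$ then defines the polynomial
\[
Z_\Omega(x)=\sum_{\sigma\colon E\to\{0,1\}}\ \prod_v f_v(\sigma|_{E(v)})\prod_{e\colon\sigma(e)=1}x_e .
\]
We also allow the unary \emph{pins} $\delta_0$ and $\delta_1$, which fix the value of an edge. Let $L_\F(n)\ge1$ be the largest arithmetic circuit complexity of $Z_\Omega$ among planar instances over $\F\cup\{\delta_0,\delta_1\}$ with at most $n$ vertices. Call $\F$
\begin{itemize}
\item \emph{path-like} if each member is a tensor product of signatures of arity at most two;
\item \emph{split} if each of these $Z_\Omega$ is a product of polynomials with at most two terms;
\item \emph{permanent-hard} if the $m\times m$ permanent has circuits of size $m^{O(1)}L_\F(m^{O(1)})$.
\end{itemize}

\begin{theorem}[Trichotomy]\label{thm:tri}
Let $\F$ be any finite set of complex-valued Boolean signatures.
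\begin{enumerate}
\item[(a)] If $\F$ is path-like or split, then $L_\F(n)=O(n)$.
\item[(b)] Otherwise, if $\F$ consists of matchgates, then $L_\F(n)=n^{\omega/2+o(1)}$.
\item[(c)] Otherwise, $\F$ is permanent-hard.
\end{enumerate}
\end{theorem}

The bound in (b) is both an upper and a lower bound. The definition of ``split'' quantifies over all instances, and this is unavoidable.

\begin{corollary}\label{cor:alg}
The set $\{f_w\}$ is permanent-hard if $w\in W$, and split otherwise.
\end{corollary}

The scope of these results is as follows. Theorems~\ref{thm:main} and~\ref{thm:mirror} use signatures of unbounded arity. They rule out an effective dichotomy for $\PlH$, but leave a non-effective one possible. Theorem~\ref{thm:tri} needs weights and pins, and concerns non-uniform circuits.

\subsection*{Connections to earlier work}

Undecidability has appeared in planar counting before. It is undecidable whether two graphs receive equally many homomorphisms from all planar graphs~\cite{MR20}. Building on this, Cai, Maran and Young~\cite{CMY26} showed that the existence of certain planar gadgets is undecidable. Those results involve domains of unbounded size. We are not aware of an earlier result showing that tractability itself is undecidable for Holant problems.

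Euler's formula was used to obtain a planar Holant algorithm in~\cite{CFGW22}. Our use of it follows small cancellation theory~\cite{LS77}. In the proof of Theorem~\ref{thm:tri}, the case in which all unary signatures are available follows the ideas of~\cite{CLX20,Bac21}. The treatment of a non-matchgate in the presence of all matchgates follows~\cite{HJKSY19}. The lower bound in (b) rests on the reduction of~\cite{CW26}.

Recent preprints announce that $\omega=9/4$~\cite{Ope26} and that the permanent needs circuits of superpolynomial size (see the account in~\cite{Goe26}). Our proofs use neither claim. Granting them, the three cases have complexities $O(n)$, $n^{9/8+o(1)}$ and superpolynomial, with no further assumption.

\subsection*{Proof Overview}

\paragraph{Signatures as tiles.}
Our signatures have many arguments but only three bits of state. Each argument copies one of these bits, so the signature spells a word in three letters $\A,\B,\Cc$. We choose this word as a concatenation of long codewords, one for each letter of a group relator. The signature then resembles a jigsaw tile, with one side per codeword.

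\paragraph{Closed puzzles.}
If the tiles fit together into a closed planar puzzle, we cut two adjacent edges and obtain a gadget that counts independent sets. Conversely, suppose that the three bits of some vertex in some instance remain distinct variables. Euler's formula then yields a closed puzzle, however irregular the instance is. So if there is no closed puzzle, every instance is easy. Whether one exists is undecidable.

\paragraph{Newton polytopes.}
For the trichotomy, edge weights let us restrict a signature or an instance to a face of its Newton polytope. Faces of dimensions one and two then determine the complexity.

\section{Preliminaries}

Graphs may have loops and parallel edges. A plane graph is specified by the cyclic orders at its vertices, with each component embedded in its own sphere.

\subsection{Gadgets and couplers}

A \emph{gadget} is a plane instance with dangling edges, or \emph{legs}, in its outer face. Its signature is obtained by summing over the internal edges. We ignore nonzero constant factors. The signature $\One_d$ is $1$ on inputs of Hamming weight one and $0$ elsewhere.

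A $2\times2$ matrix $K$ is \emph{mixing} if it is nonsingular and has at most one zero entry. The \emph{coupler} of such a matrix is the signature
\[
(a,a',b,b')\mapsto[a=a']\,[b=b']\,K(a,b).
\]
Couplers simulate spin systems. Let $H$ be an oriented plane graph without isolated vertices. Draw a closed curve around each vertex, so that the curves of adjacent vertices touch once for each edge. Place a coupler at each touching point. All segments of a curve must take the same value, so this planar instance evaluates to
\begin{equation}\label{eq:spin}
\sum_{\tau\colon V(H)\to\{0,1\}}\ \prod_{(u,v)\in E(H)}K(\tau(u),\tau(v)).
\end{equation}
A weight on one segment of a curve acts as a weight on the corresponding vertex. For $K(a,b)=1-ab$, the sum counts the independent sets of $H$. This is \numP-hard on planar graphs~\cite{Vad01}.

\subsection{Groups and pictures}

We use the following theorem of Bludov and Glass.

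\begin{theorem}[\cite{BG12}]\label{thm:BG}
There is a finitely presented group $\Gamma=\langle X\mid Q\rangle$ with undecidable word problem that has a total order invariant under left and right multiplication.
\end{theorem}

Let $W$ be the set of words that equal $1$ in $\Gamma$. We take all words and relators to be nonempty. If $g>1$ in $\Gamma$, then every nonempty product of conjugates of $g$ exceeds $1$, and symmetrically for $g<1$. Hence such a product can equal $1$ only if $g=1$. In particular, $\Gamma$ is torsion-free.

Let $R$ be a set of nonempty words over $Y\cup Y^{-1}$. A \emph{picture} over $R$ is a nonempty plane graph whose half-edges are labelled by letters, subject to two conditions. The two halves of each edge have inverse labels, and each vertex reads a word of $R$ counterclockwise from a marked half-edge.

We recall van Kampen's lemma in this form (cf.~\cite{LS77}). The word read along a simple closed curve that avoids the vertices is, in the free group, a product of conjugates of the vertex words on one side. Moreover, a picture with vertex words $r_1,\dots,r_k$ exists if and only if some product of one conjugate of each $r_i$ equals $1$ in the free group. For the ``if'' direction, draw the free cancellations as non-crossing arcs and discard closed arcs.

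\subsection{Matchgates and circuits}

A \emph{matchgate} is the signature of a gadget built from the signatures $\One_d$ and constant edge weights. Matchgates are exactly the solutions of the Matchgate Identities, a system of homogeneous polynomial equations~\cite{CG14}. They are therefore closed under limits. The support of a matchgate has constant parity. A signature $g$ of arity four with even support is a matchgate if and only if
\begin{equation}\label{eq:mgi}
g(0000)g(1111)+g(1010)g(0101)=g(1100)g(0011)+g(1001)g(0110).
\end{equation}
In particular, no coupler is a matchgate.

Circuits use $+,-,\times,\div$ and complex constants. For polynomials of polynomial degree, divisions can be removed at polynomial cost~\cite{Str73}. We use one result from~\cite{CW26}.

\begin{theorem}[{\cite[Theorem 3]{CW26}}]\label{thm:CW}
The determinant of $(x_{ij})_{i,j\le m}$ is the weighted number of perfect matchings of a $3m\times5m$ grid whose edge weights are constants or of the form $1-x_{ij}$.
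\end{theorem}

\section{The reduction}

We first turn a word into a set of tiles, and then turn the tiles into Boolean signatures.

\subsection{From words to pictures}

Let $w$ be a word over $X\cup X^{-1}$, and let $z,t$ be new letters. Let $R_w$ consist of the words
\begin{align*}
&\text{(i) } z, &&\text{(ii) } r^{\pm1}z\quad(r\in Q), &&\text{(iii) } a^{-1}z^{-1}az^2\quad(a\in X\cup X^{-1}),\\
&\text{(iv) } w^{-1}t^{-1}wtz, &&\text{(v) } z^{-2}t^{-1}zt, &&\text{(vi) } z^{-2}w^{-1}.
\end{align*}

\begin{lemma}\label{lem:positive}
There is a picture over $R_w$ if and only if $w\in W$.
\end{lemma}

\begin{proof}
In the free group, write $u\prec v$ if $u^{-1}v$ is a nonempty product of conjugates of words in $R_w$. This relation is transitive and invariant under multiplication on both sides. A picture exists if and only if $1\prec1$. The six types of words give
\[
1\prec z,\quad 1\prec r^{\pm1}z,\quad za\prec az^2,\quad w\prec t^{-1}wtz,\quad z^2\prec t^{-1}zt,\quad wz^2\prec1 .
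\]

Let $w\in W$. Consider the elements $u$ of the free group on $X$ such that $1\prec uz^m$ for some $m\ge2$. They include $1$ and all $r^{\pm1}$. By (iii), a positive power of $z$ can be moved to the right of any word over $X\cup X^{-1}$, at the price of a larger exponent. So these elements are closed under products and conjugation, and $w$ is one of them. If $1\prec wz^m$ with $m\ge3$, then
\[
1\prec t^{-1}wt\,z^{m+1}\preceq t^{-1}wt\,z^{2m-2}\prec t^{-1}(wz^{m-1})t ,
\]
so $1\prec wz^{m-1}$. By induction, $1\prec wz^2\prec1$.

Conversely, suppose that a nonempty product of conjugates of words in $R_w$ equals $1$. Map the free group to the affine maps of $\mathbb{R}$ by sending $X$ to the identity, $z$ to $s\mapsto s+1$, and $t$ to $s\mapsto s/3$. Each word of types (i)--(v) becomes the translation by $1$, and its conjugates become positive translations. So the product must use (vi).

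Now map to $\Gamma$ by sending $z$ and $t$ to $1$. Types (i)--(v) vanish, and a nonempty product of conjugates of $w^{-1}$ equals $1$. Hence $w\in W$.
\end{proof}

If a set of words is closed under inversion, then a tile and its mirror image always form a picture. For Theorem~\ref{thm:mirror} we therefore use parity. Let $R'_w$ consist of the words $r^{\pm1}$ for $r\in Q$ and the two \emph{special} words $(wtw^{-1}t^{-1})^{\pm1}$. A vertex is special if its word is.

\begin{lemma}\label{lem:parity}
If $w\in W$, then some connected picture over $R'_w$ has exactly one special vertex. Otherwise, every picture over $R'_w$ has an even number of special vertices.
\end{lemma}

\begin{proof}
If $w\in W$, then the special words lie in the normal closure of $Q$. This gives a picture with one special vertex, and we take the component of that vertex.

Let $w\notin W$. The $t$-edges of a picture form disjoint cycles that cover the special vertices. Take such a cycle with $k$ vertices, and push it slightly to one side. The resulting curve reads a product of $k$ factors $w^{\pm1}$. This product is trivial in $\Gamma$, because all words of $R'_w$ become trivial there when $t=1$. As $w$ has infinite order, the exponents sum to zero. So $k$ is even.
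\end{proof}

\subsection{Signature construction}

Consider strings over $\{\A,\B,\Cc\}$. A string \emph{cancels} if it can be emptied by repeatedly deleting two equal adjacent letters. Its positions then have a non-crossing pairing that joins equal letters.

\begin{lemma}\label{lem:code}
Given a finite set $Y$, one can compute $M\ge2$ and \emph{codewords} $c_y$, $y\in Y$, of length $14M$ with the following properties.
\begin{enumerate}
\item Each $c_y$ contains every letter at least twice, and no two adjacent letters are equal.
\item Each $c_y$ cancels after any substitution $\{\A,\B,\Cc\}\to\{\A,\B,\Cc,\text{empty}\}$ that is not a permutation.
\item Let $u,v$ be substrings of length $M$ of codewords, and let $\pi$ be a permutation of the letters. Then $\pi(u)$ is not the reverse of $v$. If $\pi(u)=v$, then $u$ and $v$ occupy the same place in the same codeword, and $\pi$ is the identity.
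\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=(\mathtt{ABACBCB})^2$, and obtain $q$ from $p$ by exchanging $\B$ and $\Cc$. Erasing $\A$, $\B$ or $\Cc$ turns $\mathtt{ABACBCB}$ into $\mathtt{BCBCB}$, $\mathtt{AACC}$ or $\mathtt{ABABB}$. Identifying two letters turns it into $\mathtt{AAACACA}$, $\mathtt{ABABBBB}$ or $\mathtt{ABAABAB}$. The square of each of these six strings cancels. Hence every nonempty concatenation of copies of $p$ and $q$ has properties 1 and~2.

Form each codeword from $M$ independent uniform blocks in $\{p,q\}$, and write all codewords in a row. If $u$ and $v$ occupy the same place and $\pi(u)=v$, then $\pi$ fixes two letters and is the identity.

Every other coincidence in property~3 pairs positions by a nonzero shift or a reflection. Then there are at least $(M-1)/2$ consecutive positions, each paired with a strictly earlier one. The letters at these positions are determined successively by the preceding letters, and they include at least $M/28-3$ whole blocks. So the coincidence has probability at most $2^{3-M/28}$.

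There are at most $12(14M|Y|)^2$ possible coincidences. For large $M$, some choice avoids all of them, and exhaustive search finds it.
\end{proof}

For a word $r$ over $Y\cup Y^{-1}$, obtain the string $\hat r$ by replacing each $y$ with $c_y$ and each $y^{-1}$ with the reverse of $c_y$. We call these substrings the \emph{sides} of $\hat r$.

\begin{definition}
For $g\colon\{0,1\}^3\to\mathbb{Z}$, the signature $f[r,g]$ has one argument for each position of $\hat r$. Its value is $g(a,b,c)$ if all arguments at letters $\A$ equal $a$, all those at $\B$ equal $b$, and all those at $\Cc$ equal $c$. Its value is $0$ on all other inputs.
\end{definition}

\subsection{Analysis of the construction}

An instance may join the tiles in any way, without respecting their sides. The next lemma repairs such irregular connections.

\begin{lemma}[Straightening]\label{lem:straight}
Suppose that the edges of a nonempty plane graph are labelled by $\A,\B,\Cc$ so that each vertex $v$ reads $\pi_v(\hat r_v)$, for a word $r_v$ and a permutation $\pi_v$ of the letters. Then there is a picture on the same vertices in which $v$ reads $r_v$.
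\end{lemma}

\begin{proof}
Write $h+1$ for the half-edge following $h$ counterclockwise. A \emph{run} is a maximal sequence of distinct edges
\[
\{h,h'\},\ \{h+1,h'-1\},\ \dots,\ \{h+k,h'-k\}
\]
such that $h,\dots,h+k$ lie in one side and $h'-k,\dots,h'$ lie in one side. The runs partition the edges. Two sides are \emph{glued} if they encode inverse letters and a single run joins all their positions.

Among all plane graphs with these vertices and these labels on the half-edges, choose one with as many glued sides as possible. It suffices to show that all sides are glued, since we can then replace each run by one edge.

First, a run on a side that is not glued has fewer than $M$ edges. Suppose otherwise. By property~3 of Lemma~\ref{lem:code}, the run joins corresponding positions of a side $y$ and a side $y^{-1}$, at vertices with the same permutation. Let $\{h,h'\}$ be its last edge, and suppose that the sides continue with $h+1$ and $h'-1$. These two half-edges have the same label. They belong to distinct edges $\{h+1,a\}$ and $\{h'-1,b\}$, which precede and follow $\{h,h'\}$ on one face.

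Replace these two edges by $\{h+1,h'-1\}$ and $\{a,b\}$, drawn inside that face. The graph remains plane and correctly labelled, the run grows, and no glued side is affected. Repeating this at both ends of the run glues two more sides, contrary to our choice.

Now suppose that $S\ge1$ sides are not glued. Delete all edges on glued sides, delete isolated vertices, and replace each remaining run by one edge. Let the resulting plane graph have $V$ vertices, $E$ edges and $F$ faces. Then $V\le S$. Each remaining side meets more than $14$ ends of runs, so $E>7S$.

Exactly $S$ corners of this graph lie between consecutive sides. Consider a face with no such corner. It cannot have length one, because adjacent letters in a side differ. It cannot have length two, because its two edges would belong to one run. Hence $F\le S+2E/3$, and Euler's formula gives
\[
2\le V-E+F\le 2S-E/3<0,
\]
a contradiction.
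\end{proof}

\begin{corollary}\label{cor:three}
Consider a planar instance over pins and signatures $f[r,g]$. Colour its edges so that, at each vertex, arguments with the same letter have the same colour. Fix three distinct colours that do not occur at pins. Let $U$ be the set of vertices whose three letters have exactly these colours. If $U\ne\emptyset$, then there is a picture on $U$ in which each vertex reads its word~$r$.
\end{corollary}

\begin{proof}
Rename the three colours $\A,\B,\Cc$, and delete all other edges. Each vertex in $U$ reads a permuted copy of its string. At every other vertex, the remaining string cancels by property~2. Replace each such vertex by non-crossing arcs that join equal letters, and discard closed arcs. Lemma~\ref{lem:straight} now applies.
\end{proof}

In the other direction, a picture yields a hard gadget.

\begin{lemma}\label{lem:open}
Given a connected picture with vertex words $r_v$, and functions $g_v$, there is a gadget over the signatures $f[r_v,g_v]$ with signature
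\[
(a,a',b,b')\mapsto[a=a']\,[b=b']\sum_{c\in\{0,1\}}\prod_v g_v(a,b,c).
\]
\end{lemma}

\begin{proof}
Replace each edge of the picture by $14M$ parallel edges, and put $f[r_v,g_v]$ at $v$. In one bundle, take two adjacent edges labelled $\A$ and $\B$. Make the face between them the outer face, and cut both edges. Every bundle still contains all three letters. By connectivity, all vertices have the same state $(a,b,c)$ in any assignment of nonzero weight.
\end{proof}

\subsection{Proof of the undecidability theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first treat the set $\F=\{f[r,\One_3]:r\in R_w\}$.

Let $w\in W$. By Lemma~\ref{lem:positive}, there is a picture over $R_w$, and we take one of its components. Lemma~\ref{lem:open} gives the coupler of $K(a,b)=1-ab$. By~\eqref{eq:spin}, $\PlH(\F)$ is \numP-hard. On general graphs, the same gadget exists for every $w$: join two copies of one signature argument by argument, and cut an $\A$-edge and a $\B$-edge.

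Let $w\notin W$, and consider a planar instance over $\F\cup\{\delta_0,\delta_1\}$. We maintain a representation of each edge as a constant, a Boolean variable, or a negated variable. Initially each edge has its own variable. Imposing an equation between two such terms eliminates a variable, changes nothing, or shows that the value of the instance is zero.

First impose the pins, and the equalities between arguments with the same letter at each vertex. Each other vertex is left with a constraint $\One_3(\ell_1,\ell_2,\ell_3)$. Up to symmetry, the following rules replace such a constraint by equivalent equations:
\[
\begin{array}{ll@{\qquad\qquad}ll}
\ell_1\equiv1: & \ell_2=\ell_3=0, & \ell_1\equiv\ell_2: & \ell_1=0,\ \ell_3=1,\\
\ell_1\equiv0: & \ell_2=\neg\ell_3, & \ell_1\equiv\neg\ell_2: & \ell_3=0.
\end{array}
\]
Apply them for as long as possible, and assume that no contradiction occurs. A remaining constraint would involve three distinct variables. Colour each edge by its variable, using one extra colour for constants. Corollary~\ref{cor:three} would then give a picture over $R_w$, contrary to Lemma~\ref{lem:positive}.

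So no constraint remains. If $k$ variables are left, the instance has value $2^k$. This algorithm runs in polynomial time. It also shows that $Z_\Omega$ is zero or a monomial times $k$ binomials, so $\F$ is split.

Finally, let $f_w$ be the tensor product of the members of $\F$, with the arguments of each factor consecutive. A planar instance over $f_w$ is also a planar instance over $\F$. Conversely, we obtain any one factor from $f_w$ by closing the others with loops. Indeed, each $\hat r$ cancels when $\B$ and $\Cc$ are identified. The corresponding non-crossing loops admit the state $(1,0,0)$, so they contribute a positive constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}]
Let $\F_w=\{f[r,g_r]:r\in R'_w\}$, where $g_r(a,b,c)=(-1)^{abc}$ for special $r$ and $g_r=1$ otherwise. Reversing the arguments of $f[r,g_r]$ gives $f[r^{-1},g_r]$, so $\F_w$ is closed under reversal.

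If $w\in W$, then Lemmas~\ref{lem:parity} and~\ref{lem:open} give the coupler of
\[
K(a,b)=\sum_c(-1)^{abc}=2(1-ab),
\]
and the problem is \numP-hard.

Let $w\notin W$. In a given instance, merge edges that have the same letter at some vertex, and give each resulting class a Boolean variable. The value of the instance is $\sum_y(-1)^{P(y)}$, where $P$ is the sum over all special vertices of the product of their three variables.

By Corollary~\ref{cor:three} and Lemma~\ref{lem:parity}, each product of three distinct variables occurs an even number of times. As a function over $\mathbb{F}_2$, the polynomial $P$ therefore has degree at most two. Such sums are computable in polynomial time by reducing the quadratic form to normal form~\cite{CCLL10}.
\end{proof}

\section{The trichotomy}

Fix a finite set $\F$. We may assume that its members are nonzero.

\subsection{Gadgets}

We now allow each edge of a gadget, including its legs, to have a weight $ct^a$ with $c\in\mathbb{C}$ and $a\in\mathbb{Z}$. If the signature is $t^k(g+O(t))$ with $g\neq0$, we call $g$ the \emph{limit} of the gadget. The \emph{available} signatures form the smallest set that contains $\F$ and the pins and is closed under such limits and nonzero scalar multiples.

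The \emph{polytope} of a signature is the convex hull of its support. The restriction of an available signature to a face of its polytope is available: choose the exponents $a$ on the legs so that their linear form is minimised on that face. The \emph{length} of a one-dimensional face is the Hamming distance between its endpoints.

For a polynomial $P$, let $\rho(P)$ be the largest border rank of its tensor of third derivatives at any point. Let $\rho_\F(n)$ be the maximum of $\rho(Z_\Omega)$ over the instances in the definition of $L_\F(n)$.

\begin{lemma}\label{lem:closure}
Let $\F'$ be a finite set of available signatures. If $\F'$ is permanent-hard, then so is $\F$. Moreover, $\rho_{\F'}(n)\le\rho_\F(O(n))$.
\end{lemma}

\begin{proof}
By induction, it suffices to add one limit $g$. Replace each of the $N$ occurrences of $g$ in $\Omega$ by its gadget. This gives an instance of size $O(n)$. Substituting the gadget weights into its polynomial yields $t^{kN}(Z_\Omega+O(t))$, a Laurent polynomial in $t$ with $O(n)$ possible exponents. Division elimination and interpolation recover $Z_\Omega$ at polynomial cost. The quantity $\rho$ does not increase under affine substitutions, scaling or limits.
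\end{proof}

\begin{lemma}\label{lem:matrices}
If $K$ is mixing, then every nonsingular $2\times2$ matrix is a product of copies of $K$, $K^{\mathsf T}$ and nonsingular diagonal matrices.
\end{lemma}

\begin{proof}
For generic diagonal $D$, the matrix $KDK^{\mathsf T}$ has no zero entry. So we may assume that $K=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $abcd\ne0$. Up to diagonal factors, a matrix without zero entries is determined by its cross-ratio $ad/bc$. The cross-ratio of $K\operatorname{diag}(1,s)K$ is
\[
1+\frac{s(ad-bc)^2}{bc\,(a+ds)^2},
\]
which takes every value other than $1$ at some $s\ne0$. This gives all nonsingular matrices without zero entries. Every nonsingular matrix is a product of two of them.
\end{proof}

\begin{lemma}\label{lem:coupler}
If a coupler is available, then $\F$ is permanent-hard.
\end{lemma}

\begin{proof}
By~\eqref{eq:spin}, we can simulate planar spin systems with interaction $K$ and arbitrary vertex weights. By Lemma~\ref{lem:matrices}, paths simulate every nonsingular interaction matrix. The identity
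\[
[z=1-xy]=z+xy(1-2z)\qquad(x,y,z\in\{0,1\})
\]
expresses a NAND gate as a sum over the spin at the centre of a star with three nonsingular interactions.

Crossings of wires can be replaced by NAND gates~\cite{McC81}. So a planar NAND circuit of polynomial size can output $0$ exactly when its input is an $m\times m$ permutation matrix. Simulate this circuit, give the inputs the weights $x_{ij}$, and give the output weight $0$. The resulting sum is the permanent. Now apply Lemma~\ref{lem:closure}.
\end{proof}

A \emph{tap} is the indicator function of $\{(0,0,\beta,\beta),(1,1,\bar\beta,\bar\beta)\}$ for some bit $\beta$. When its first two legs subdivide an edge, the other two expose the value of that edge, or its negation, on a side of our choice.

\begin{lemma}\label{lem:tap}
If the polytope of an available signature has a one-dimensional face of length at least three, then a tap is available.
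\end{lemma}

\begin{proof}
Restrict to the face and pin its constant coordinates. This gives a signature of arity $k\ge3$ with support $\{\alpha,\bar\alpha\}$. While $k\ge5$ and two cyclically adjacent bits of $\alpha$ agree, join them by a loop.

At the end, $k\in\{3,4\}$ or $\alpha$ alternates. In either case, the reverse of $\alpha$ is a rotation of $\alpha$. We can therefore join two copies, placed as mirror images, along $k-2$ legs. The support of the result is $(\alpha_1,\alpha_2,\alpha_2,\alpha_1)$ and its complement. Rotating and weighting one leg gives a tap.
\end{proof}

\subsection{Analysis of the polytopes}

An affine plane contains at most four points of $\{0,1\}^d$, since it projects injectively to two of the coordinates. So a two-dimensional face of a $0/1$-polytope is a triangle or a parallelogram. For the Newton polytope of a multilinear polynomial, call a parallelogram \emph{balanced} if the products of the coefficients on its two diagonals agree.

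\begin{lemma}\label{lem:cube}
A $0/1$-polytope without triangular faces is a product of segments on disjoint sets of coordinates. If it is the Newton polytope of a polynomial and all its parallelograms are balanced, then the polynomial is a monomial times a product of binomials.
\end{lemma}

\begin{proof}
A polytope whose two-dimensional faces are centrally symmetric is a Minkowski sum of segments parallel to its edges~\cite[Section~7.3]{Zie95}. These edges have entries in $\{0,\pm1\}$, and the width in each coordinate is at most one. Hence the segments use disjoint coordinates. If all parallelograms are balanced, the ratio of the coefficients is the same along all parallel edges. This gives the factorisation.
\end{proof}

Call $\F$ \emph{stranded} if the polytope of each member is a product of segments of length two, possibly a single point.

\begin{lemma}\label{lem:nonsplit}
Suppose that $\F$ is not split. If a tap is available or $\F$ is stranded, then a coupler is available.
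\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cube}, the Newton polytope of some $Z_\Omega$ has a face $\Phi$ that is a triangle or an unbalanced parallelogram. Call an edge of $\Omega$ \emph{active} if its value is not constant on $\Phi$. Put two active edges in the same class if their values are equal on all vertices of $\Phi$, or opposite on all of them.

We claim that some vertex of $\Omega$ meets two classes. Otherwise the classes can be flipped independently, and each flip multiplies the coefficient by a fixed nonzero factor. These flips span a cube that lies in the Newton polytope and contains $\Phi$. Then $\Phi$ is a face of that cube and is a balanced parallelogram, a contradiction.

Cut all inactive edges, and pin both ends to their values on $\Phi$. At the vertex just found, two consecutive active edges $e,e'$ belong to different classes. They now lie on a common face, which we make the outer face.

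If a tap is available, insert one into each of $e$ and $e'$, with the spare legs in the outer face. If $\F$ is stranded, simply cut $e$ and $e'$. In that case, each signature pairs its non-constant arguments and forces the values in a pair to be equal or to be opposite. Following these pairs from $e$ traces a closed strand that avoids $e'$. So the two ends of $e$ are still forced to agree, and the same holds for $e'$.

Finally, choose weights $t^{a}$ on the edges so that the limit retains exactly the assignments in $\Phi$. These assignments are distinguished by their values on $e$ and $e'$. The limit is thus $[a=a'][b=b']K(a,b)$, where $K$ lists the coefficients on $\Phi$. Either $K$ has exactly one zero entry, or it has none and is nonsingular. So $K$ is mixing.
\end{proof}

\begin{lemma}\label{lem:one}
Suppose that $\F$ is not path-like, and that the polytope of an available signature has a one-dimensional face of length one. Then a tap is available.
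\end{lemma}

\begin{proof}
Pins and weights make all nonzero unary signatures available. Let $g$ be an available signature of least arity $d$ that is not path-like. Then $d\ge3$. Also, $g$ is not a tensor product, since otherwise unary signatures would isolate a smaller factor that is not path-like.

Attaching unary signatures to one leg of $g$ produces a two-dimensional space of signatures, all path-like by minimality. There are finitely many partitions of the other legs into blocks of size at most two, and being a product over a given partition is a closed condition. So one partition works for the whole space. In a two-dimensional space of product tensors, only one factor varies. Since $g$ is not a tensor product, there is only one block, and $d=3$.

Suppose first that a mixing matrix is available as a binary signature. By Lemma~\ref{lem:matrices}, all nonsingular matrices are. Applying such matrices to the legs turns $g$ into the ternary equality or into $\One_3$~\cite{DVC00}. A triangle of three copies of $\One_3$ has signature $\frac12\big((1,1)^{\otimes3}-(1,-1)^{\otimes3}\big)$, which can in turn be transformed into the ternary equality. So Lemma~\ref{lem:tap} applies.

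Suppose now that no mixing matrix is available. For each leg of $g$, the above space of $2\times2$ matrices contains a nonsingular one, as otherwise $g$ would be a tensor product. Its generic member is then diagonal or antidiagonal, and so is the whole space. Thus any two arguments of $g$ are always equal or always opposite on its support. The polytope of $g$ is a segment of length three, and Lemma~\ref{lem:tap} applies again.
\end{proof}

\begin{lemma}\label{lem:two}
Suppose that all one-dimensional faces of all available signatures have length two, and that $\F$ is not stranded. Then all nonzero matchgates are available, and $\F$ consists of matchgates.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cube}, some member of $\F$ has a triangular face. Its vertices have pairwise distance two. After pinning the constant coordinates, the support therefore consists of the three neighbours of a point $\alpha\in\{0,1\}^3$.

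Two coordinates of $\alpha$ agree. Pinning the third to its value in $\alpha$ gives the disequality $\One_2$, up to a weight. With disequalities and weights on the legs, we obtain $\One_3$. Joining $\One_d$ and $\One_3$ through a disequality gives $\One_{d+1}$. So all nonzero matchgates are available.

Let $f\in\F$ have arity $d$. The graph of a polytope is connected, so the support of $f$ has constant parity. Attaching disequalities does not affect whether $f$ is a matchgate, so we may assume that $f(0,\dots,0)=1$. Identify $f$ with the even element $\sum_S f(S)\xi_S$ of the exterior algebra on $\xi_1,\dots,\xi_d$.

Consider two operations: exchanging $\xi_i$ with $\xi_{i+1}$, and multiplying by $1+c\,\xi_i\xi_{i+1}$. Each is performed by attaching a signature of arity four to two adjacent legs. The first is a crossing with value $-1$ on $1111$. The second is a pair of parallel wires with an extra entry $c$ that maps $00$ to $11$. Both satisfy~\eqref{eq:mgi}. Composing them, matchgates can multiply $f$ by any $1+c\,\xi_i\xi_j$.

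Use such factors to remove the part of degree two. If a non-constant term remains, take one of least degree. It spans with the constant term a face of length at least four, contrary to our assumption. So the result is $1$, a product of pins. Undoing the multiplications shows that $f$ is a matchgate.
\end{proof}

\subsection{Proof of the trichotomy}

It remains to establish the two bounds in case (b). The upper bound is nested dissection~\cite{LRT79,Yus08}. We include the argument because we need a circuit for the Pfaffian itself.

\begin{lemma}\label{lem:upper}
If $\F$ consists of matchgates, then $L_\F(n)\le n^{\omega/2+o(1)}$.
\end{lemma}

\begin{proof}
Substitute the matchgates. By FKT, $Z_\Omega$ is a constant times the Pfaffian of a skew-symmetric matrix over $\mathbb{C}(x)$ whose graph is planar, has bounded degree, and has $O(n)$ vertices. Assume that $Z_\Omega\ne0$.

By the planar separator theorem~\cite{LT79}, we can recursively split each vertex set $U$ into two parts of size at most $2|U|/3$ by removing $O(\sqrt{|U|})$ edges. Let $b(U)$ be the number of edges leaving $U$. A vertex of $U$ is \emph{interior} if it meets none of them.

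Process the sets from the bottom up. In $U$, eliminate a maximal set of remaining interior indices whose principal block is nonsingular. Record the Pfaffian of that block and pass to the Schur complement. The interior indices that survive span a zero block. Their rows are independent and supported on at most $b(U)$ columns, so at most $b(U)$ of them survive. Hence the matrix handled at a set with parts $U_1,U_2$ has dimension $k=O(b(U_1)+b(U_2))$.

The pivots depend only on $\Omega$, and can be built into the circuit. Recursive block elimination then takes $O(k^\tau)$ operations, for any fixed $\tau>\omega$. Let $b_i(U)$ count the edges leaving $U$ that were removed at depth $i$. Summing over the sets of any one depth gives $\sum_U b_i(U)^\tau=O(n^{\tau/2})$. There are $O(\log n)$ depths, so the total cost is $O(n^{\tau/2}\log^{\tau+1}n)$.
\end{proof}

\begin{lemma}\label{lem:lower}
If $\One_1,\dots,\One_4$ are available, then $L_\F(n)=\Omega(n^{\omega/2})$.
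\end{lemma}

\begin{proof}
Let a circuit of size $s$ compute a polynomial $P$. By Baur and Strassen~\cite{BS83}, a circuit of size $O(s)$ computes its gradient. Expand this circuit to second order at a point where no denominator vanishes. The quadratic parts of all outputs are linear combinations of $O(s)$ products of two linear forms. So the tensor of third derivatives of $P$ has rank $O(s)$ on a dense set, and $\rho(P)=O(s)$.

For $m\times m$ matrices $A,B,C$, we have
\[
\det\begin{pmatrix}I&A&0\\0&I&B\\C&0&I\end{pmatrix}=1+\operatorname{tr}(ABC)+\text{terms of higher degree}.
\]
Thus $\rho(\det_{3m})$ is at least the border rank of $m\times m$ matrix multiplication, which is at least $m^\omega$~\cite{Bin80}. Theorem~\ref{thm:CW} and Lemma~\ref{lem:closure} give $\rho_\F(O(m^2))\ge m^\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
If $\F$ is path-like, then every instance decomposes into paths and cycles, which are evaluated by multiplying $2\times2$ matrices. If $\F$ is split, the factors of the multilinear polynomial $Z_\Omega$ use disjoint variables. In both cases, $O(n)$ operations suffice.

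Assume that $\F$ is neither path-like nor split. Suppose first that a coupler is available. Then $\F$ is permanent-hard by Lemma~\ref{lem:coupler}. It does not consist of matchgates, since otherwise every available signature would be a matchgate. This is case (c).

Suppose now that no coupler is available. By Lemma~\ref{lem:nonsplit}, no tap is available and $\F$ is not stranded. By Lemmas~\ref{lem:tap} and~\ref{lem:one}, all one-dimensional faces of available signatures have length two. Lemma~\ref{lem:two} shows that $\F$ consists of matchgates and that every $\One_d$ is available. Lemmas~\ref{lem:upper} and~\ref{lem:lower} give $L_\F(n)=n^{\omega/2+o(1)}$. This is case (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
The proof of Theorem~\ref{thm:main} shows that $\{f_w\}$ is split if $w\notin W$. If $w\in W$, it constructs a coupler from $f_w$, and Lemma~\ref{lem:coupler} applies.
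\end{proof}

\end{document}
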